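\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,esint}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\hA}{\widehat{A}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Boundary regularity and Liouville theorems without a rate]{Large-scale boundary regularity and Liouville theorems in stochastic homogenization without a rate}
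\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study divergence-form elliptic systems whose coefficients are stationary and ergodic, with no assumption of symmetry, smoothness or mixing. We prove the large-scale Lipschitz estimate at a $C^{1,\alpha}$ boundary, for the Dirichlet and the Neumann condition. We also show that, almost surely, every homogeneous polynomial solution of the homogenized system, in the whole space or in a half-space, is the leading term of a solution of the random system. This gives Liouville theorems and large-scale $C^{k,1}$ estimates of all orders. Beyond the first-order interior theory, such results previously required a rate of homogenization. The proof follows the large-scale harmonic measure, and higher-order analogues of it, from one scale to the next. Their increments are square summable and have the cancellation of martingale differences.
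\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivations}
Let $d\ge2$ and $m\ge1$, and let $\cL_\e=-\nabla\cdot(A(X/\e)\nabla)$ act on $\R^m$-valued functions. Here $A(X)$ is a linear map of $\R^{m\times d}$, measurable in $X\in\R^d$, and the field $A$ is random with law $\bP$. We make two assumptions.
\begin{itemize}
\item Ellipticity: for some $\Lambda\ge1$ and all $E\in\R^{m\times d}$,
\begin{equation}\label{ell}
A(X)E\cdot E\ge\Lambda^{-1}|E|^2,\qquad |A(X)E|\le\Lambda|E|.
\end{equation}
\item Stationarity and ergodicity:
\begin{equation}\label{erg}
\bP\text{ is invariant and ergodic under the shifts }A\mapsto A(\cdot+Z),\ Z\in\R^d.
\end{equation}
\end{itemize}
Then $\cL_\e$ homogenizes almost surely to an operator with a constant tensor $\hA$.

For periodic coefficients, Avellaneda and Lin proved Lipschitz estimates up to the boundary, uniformly in $\e$ \cite{AL87}, and Liouville theorems of all orders \cite{AL89}. The Neumann condition was treated in \cite{KLS,ASh}. This theory extends to almost periodic and random coefficients when a suitable rate of homogenization is available \cite{ASm,ASh,AKM}. Under \eqref{erg} alone, Gloria, Neukamm and Otto \cite{GNO} obtained the \emph{interior} large-scale Lipschitz and $C^{1,\alpha}$ estimates and the \emph{first-order} Liouville theorem; see also \cite{BDKY}. At that level the ergodic theorem suffices, because the gradient of the corrector is stationary.

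Half-space correctors and higher-order correctors do not have stationary gradients. They have been constructed by summing the contributions of the dyadic scales absolutely. If $\kappa(r)$ denotes the modulus of sublinearity of the corrector and the flux corrector, the higher-order theory of Fischer and Otto \cite{FO} assumes
\begin{equation}\label{dini}
\sum_{j}\kappa(2^j)<\infty .
\end{equation}
The half-space theories of Fischer and Raithel \cite{FR} and Raithel \cite{Ra} assume stronger conditions of the same kind, and the finer estimates of \cite{BFJR} use quantitative decorrelation. Condition \eqref{dini} does not follow from \eqref{erg}. For a laminate, $\kappa$ measures the error in the ergodic theorem, which may decay arbitrarily slowly \cite{Kr}.

Qualitative homogenization cannot replace \eqref{dini} either. In the plane, let
\[
A=a(r)\,e_r\otimes e_r+a(r)^{-1}e_\theta\otimes e_\theta,\qquad \frac1{a(r)}=1-\frac1{\log r}\quad\text{for large }r .
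\]
Then $A\to I$ at infinity, but the solutions obtained by separation of variables behave like $(r/\log r)^k\sin k\theta$. For $k=1$ this is a sublinear solution vanishing on a line, so the boundary Lipschitz estimate fails. For scalar equations, the boundary Harnack principle needs no rate (see \cite{Ny} for a recent general form). It compares positive solutions with one another and does not exclude such logarithms.

The question is therefore whether stationarity and ergodicity alone imply the boundary Lipschitz estimate and the higher-order theory. To our knowledge this has remained open. We show that they do.

\subsection{Statement of main results}
Let $\Sigma=\{x_d=0\}$. We treat three cases together:
\begin{itemize}
\item[(W)] $D=\R^d$, with no boundary condition;
\item[(D)] $D=\{x_d>0\}$, with $u=0$ on $\Sigma$;
\item[(N)] $D=\{x_d>0\}$, with $(A\nabla u)e_d=0$ on $\Sigma$.
\end{itemize}
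The assumptions are invariant under rotations, so $e_d$ stands for any fixed direction. Put $D_r=D\cap B_r(0)$ and
\[
\|u\|_r=\Big(\fint_{D_r}|u|^2\Big)^{1/2},\qquad \dist_r(u,V)=\inf_{v\in V}\|u-v\|_r .
\]
A \emph{solution in $D_r$} is a weak solution $u\in H^1(D_r)$ of $\cL_1u=0$ that satisfies the boundary condition on $\Sigma\cap B_r(0)$. A solution in $D$ is a solution in every $D_r$. Let $\cA_k$ be the space of solutions in $D$ with $\|u\|_r=O(r^{k+1/2})$ as $r\to\infty$.

For a constant elliptic tensor $B$, let $\cP_k(B)$ be the space of polynomials of degree at most $k$ that solve the same problem with $B$ in place of $A$. Let $\cH_k$ consist of the elements of $\cP_k(\hA)$ that are homogeneous of degree $k$.

\begin{theorem}\label{thm.Liou}
Assume \eqref{ell} and \eqref{erg}. In each of the cases {\rm(W), (D), (N)}, the following statements hold almost surely for all integers $k\ge0$.
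\begin{itemize}
\item[(i)] For every $q\in\cH_k$ there is a solution $u$ in $D$ such that
\begin{equation}\label{asym}
\lim_{r\to\infty}r^{-k}\|u-q\|_r=0 .
\end{equation}
\item[(ii)] Every solution $u$ in $D$ with $\liminf_{r\to\infty}r^{-k-1}\|u\|_r=0$ satisfies \eqref{asym} for some $q\in\cH_k$.
\end{itemize}
The solutions with $\|u\|_r=O(r^k)$ are exactly the elements of $\cA_k$, and $\dim\cA_k=\dim\cP_k(\hA)$.
\end{theorem}

For $k=1$, part (i) gives the sublinear half-space correctors.

\begin{theorem}\label{thm.reg}
Assume \eqref{ell} and \eqref{erg}, and let $k\ge1$. In each of the three cases there is an almost surely finite random variable $r_*$ such that, for $r_*\le r\le R$ and every solution $u$ in $D_R$,
\begin{equation}\label{Ck1}
\dist_r(u,\cA_{k-1})\le C\Big(\frac rR\Big)^k\|u\|_R ,
\end{equation}
where $C$ depends only on $d$, $m$, $\Lambda$ and $k$.
\end{theorem}

\begin{theorem}\label{thm.Lip}
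Assume \eqref{ell} and \eqref{erg}. Let $\Omega$ be a bounded $C^{1,\alpha}$ domain, $\alpha>0$, with $0\in\partial\Omega$. There is an almost surely finite random variable $r_*$, independent of $\e$, with the following property. Let $u_\e\in H^1(\Omega\cap B_1)$ satisfy $\cL_\e u_\e=0$ in $\Omega\cap B_1$, with zero Dirichlet or zero Neumann data on $\partial\Omega\cap B_1$. Then
\begin{equation}\label{Lip}
\fint_{\Omega\cap B_r}|\nabla u_\e|^2\le C\fint_{\Omega\cap B_1}|\nabla u_\e|^2\qquad\text{for }\e r_*\le r\le1,
\end{equation}
where $C$ depends only on $d$, $m$, $\Lambda$ and $\Omega$.
\end{theorem}

By stationarity, the analogue of \eqref{Lip} holds at any other given boundary point, with a random scale whose law does not depend on $\e$. We give no rate in \eqref{asym} and no moment bound for $r_*$. The exponent in \eqref{Ck1} is optimal already for constant coefficients.

Statements with a loss in the exponent, such as the dimension of $\cA_k$, follow from qualitative homogenization (compare \cite{AK}), and we claim no novelty for them. They hold in the planar example above. The new points are the limit \eqref{asym} and the endpoint estimates \eqref{Ck1} and \eqref{Lip}, all of which fail in that example.

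\subsection{Proof sketch}
The starting point is an idea of Shen and Zhuge \cite{SZ}, who build on \cite{KS}. For rough periodic coefficients the harmonic measure may be singular. They replace it by its average over surface balls of the size of the period, the \emph{large-scale harmonic measure}. They control this average through translation invariance across the boundary, which prevents energy from concentrating in a boundary layer.

We take the same average at every scale $r_j=L^j$. In case (D), let $M_j(Q)u$ be a smooth average of the conormal derivative of $u\in\cA_1$ at scale $r_j$ around $Q\in\Sigma$. If $m=1$ and $u>0$, this is the large-scale harmonic measure with pole at infinity. It records the slope of $u$ at scale $r_j$, so we must show that it has a finite nonzero limit as $j\to\infty$. There are three steps.

First, we compare $A$ at scale $r_j$ with a constant tensor $A_j$ that depends on the scale. The errors are then square summable in $j$, with no quantitative hypothesis. This is a stationary form of Dorronsoro's estimate \cite{Do}. Stationarity across $\Sigma$ controls the boundary layer, and so plays the part of the Rellich estimate in \cite{SZ}.

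Second, $M_{j-1}-M_j$ is a tangential divergence, because both terms are averages of the same flux. Thus $M_j$ behaves like a martingale with square summable relative increments. A stopping time argument on $\Sigma$, transferred to the probability space in the manner of Calder\'on \cite{Ca}, gives convergence. The use of square functions for elliptic measure and Green functions is familiar from \cite{FKP,DLM}.

Third, for $k\ge2$ the averaged Cauchy data of $u\in\cA_k$ cannot be used directly, since far from the origin they are dominated by solutions of lower order. We match $u$ near $Q$ with an element of $\cA_{k-1}$, take the leading term of that element at infinity, and differentiate it in $Q$. The result has the same two properties as $M_j$, and the proof proceeds by induction on $k$.

\subsection{Notations}
\begin{itemize}
\item We write $X=(x',x_d)$ and identify $\Sigma$ with $\R^{d-1}$. For $Q\in\Sigma$, $\Delta_r(Q)=\Sigma\cap B_r(Q)$. Centers are omitted when they are $0$. The tangential gradient is $\nabla'$.
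\item The Cauchy data of a solution are the trace $\gamma_0u=u|_\Sigma$ and the distribution $\gamma_1u=(A\nabla u)e_d|_\Sigma$, defined by
\[
\langle\gamma_1u,v|_\Sigma\rangle=-\int_{\{x_d>0\}}A\nabla u\cdot\nabla v
\]
for test functions $v$. For $p\in\cP_k(B)$, $\gamma_1p$ is formed with $B$.
\item $|p|$ is the Euclidean norm of the coefficients of a polynomial $p$.
\item In Sections \ref{sec.approx}--\ref{sec.proofs} we fix one of the three cases and an integer $k\ge1$. We put $r_j=L^j$, where $L=L(d,m,\Lambda,k)\ge4$ is chosen in Proposition \ref{prop.A}. The constants in $\lesssim$, $\simeq$ and $O(\cdot)$ are deterministic and depend only on $d,m,\Lambda,k$.
\item ``For large $j$'' means for all $j$ beyond an almost surely finite random index. The symbol $o(1)$ is a random sequence, independent of the solution considered, that tends to $0$ almost surely.
\item ``At unit scale'' means after replacing $A$ by $A(r_j\cdot)$ and each function $u$ by $r_j^{-k}u(r_j\cdot)$.
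\end{itemize}

\textbf{Organization.} Section \ref{sec.approx} contains the square summable approximation. In Section \ref{sec.M} we define the maps $M_j$ and prove that they converge. Theorems \ref{thm.Liou} and \ref{thm.reg} are proved in Section \ref{sec.proofs}, and Theorem \ref{thm.Lip} in Section \ref{sec.dom}. The standard facts we use are listed in Appendix \ref{app.A}, and Appendix \ref{app.B} contains a maximal inequality.

\section{Square summable approximation}\label{sec.approx}

\subsection{Boundary layers of stationary fields}
Let $F$ and $G=AF$ be the stationary gradient and flux fields of Appendix \ref{app.A}. Put $F_j=\fint_{B_{r_j}}F$ and $G_j=\fint_{B_{r_j}}G$. By the ergodic theorem, for large $j$ the tensor
\[
A_j=G_jF_j^{-1}
\]
is well defined and uniformly elliptic, and $A_j\to\hA$.

Let $U^\pm=B_1\cap\{\pm x_d>0\}$, and let $\mathsf P^\pm$ be the orthogonal projection of $L^2(U^\pm;\R^d)$ onto $\nabla H^1(U^\pm)$. For $f\in L^2(B_1;\R^d)$ define
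\begin{align*}
[f]^2&=\inf_{\chi\in H_0^1(U^+\cup U^-)}\Big(\|f-\nabla\chi\|_{L^2(B_1)}^2+\|\chi\|^2_{L^2(B_1)}\Big),\\
\{f\}^2&=\sum_\pm\sum_{|\beta|\le k}\|\mathsf P^\pm(X^\beta f)\|^2_{L^2(U^\pm)} .
\end{align*}
For a tensor field such as $F$, these squares are summed over the rows of $FE$, with $E$ running through the standard basis of $\R^{m\times d}$. Set
\begin{gather*}
\delta_j^2=|F_j-F_{j+1}|^2+|G_j-G_{j+1}|^2+[F(r_j\cdot)-F_j]^2+\{G(r_j\cdot)-G_j\}^2,\\
\eta_j=\sum_{i\ge j}2^{j-i}\delta_i .
\end{gather*}

\begin{lemma}\label{lem.sq}
We have $\sum_{j\ge0}\E\,\eta_j^2\lesssim1$. In particular, $\delta_j\le\eta_j\to0$ almost surely.
\end{lemma}

\begin{proof}
By Young's inequality it suffices to bound $\sum\E\,\delta_j^2$. The quantity $\delta_j^2$ is a finite sum of terms $\|\cT(f(r_j\cdot))\|^2$. Here $f$ is a row of $FE$ or $GE$, and $\cT$ is a bounded linear map from $L^2(B_L;\R^d)$ to a Hilbert space that annihilates constants and does not depend on $j$. (Note that $[\cdot]$ is a Hilbert quotient norm.) We extend $\cT$ to complex fields.

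By Bochner's theorem,
\[
\E\,[f(X)\otimes f(Y)]=\sum_{n=1}^d\int_{\R^d}e^{i\xi\cdot(X-Y)}c_n(\xi)\otimes\overline{c_n(\xi)}\,d\nu(\xi),
\]
where $\sum_n|c_n|^2=1$ and $\nu(\R^d)=\E|f|^2\lesssim1$. For $\nu$-a.e.\ $\xi\ne0$, the vector $c_n(\xi)$ is a multiple of $\xi$ if $f$ is curl free, and $c_n(\xi)\cdot\xi=0$ if $f$ is divergence free. Expansion in an orthonormal basis of the target of $\cT$ gives
\[
\E\|\cT(f(r_j\cdot))\|^2=\sum_n\int\big\|\cT\big(c_n(\xi)e^{ir_j\xi\cdot X}\big)\big\|^2d\nu(\xi).
\]
Since $\sum_j\min\{(r_j|\xi|)^2,(r_j|\xi|)^{-1}\}\lesssim1$ for all $\xi$, it is enough to prove
\begin{equation}\label{wave}
\|\cT h\|^2\lesssim|c|^2\min\{t^2,t^{-1}\}\qquad\text{for }h=ce^{i\theta\cdot X},\quad t=|\theta|,
\end{equation}
where $h$ is curl free for the terms with $F$ and divergence free for the terms with $G$.

For $t\le1$, \eqref{wave} holds because $\cT c=0$. Let $t>1$. The averages of $h$ over $B_1$ and $B_L$ are $O(|c|/t)$, so it remains to bound $[h]$ or $\{h\}$. Choose a cutoff $\zeta\in C_0^\infty(U^+\cup U^-)$ with $0\le\zeta\le1$ and $|\nabla\zeta|\lesssim t$, equal to $1$ outside a layer of thickness $1/t$ along $\partial U^+\cup\partial U^-$.

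If $c$ is a multiple of $\theta$, then $h=\nabla\phi$ with $|\phi|=|c|/t$. The choice $\chi=\zeta\phi$ gives $[h]^2\lesssim|c|^2/t$.

If $c\cdot\theta=0$, then $h_a=\sum_b\partial_b\sigma_{ab}$, where $\sigma_{ab}=-it^{-2}(c_a\theta_b-c_b\theta_a)e^{i\theta\cdot X}$ is skew-symmetric. The field $\sum_b\partial_b(\zeta X^\beta\sigma_{ab})$ is divergence free and compactly supported in $U^+\cup U^-$, so $\mathsf P^\pm$ annihilates it. It differs from $X^\beta h$ by $O(|c|t^{-1/2})$ in $L^2(B_1)$. Hence $\{h\}^2\lesssim|c|^2/t$.
\end{proof}

\subsection{Local approximation of polynomials}
It is essential that the error in the next lemma is linear in $\delta_j$.

\begin{lemma}\label{lem.S}
For large $j$ there is a linear map $S_j$ from $\cP_k(A_j)$ to the solutions in $D_{r_j}$ such that, at unit scale,
\begin{equation}\label{S}
\|S_jp-p\|_1\lesssim\delta_j\|p\|_1,\qquad
|\langle\gamma_iS_jp-\gamma_ip,g\rangle|\lesssim\delta_j\|p\|_1\|g\|_{C^1}
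\end{equation}
for $i=0,1$ and $g\in C_0^\infty(\Delta_{1/2})$.
\end{lemma}

\begin{proof}
We work at unit scale, with $\|p\|_1=1$. By the definition of $[\cdot]$ there are functions $\chi_E\in H_0^1(U^+\cup U^-;\R^m)$, linear in $E$, such that
\[
\|\chi_E\|_{L^2(B_1)}+\|(F-F_j)E-\nabla\chi_E\|_{L^2(B_1)}\lesssim\delta_j|E| .
\]
Let $E(X)=F_j^{-1}\nabla p(X)$, a polynomial with bounded coefficients, and let $w(X)=p(X)+\chi_{E(X)}(X)$. Then $w=p$ on $\partial U^\pm$ and $\|w-p\|_1\lesssim\delta_j$. In $L^2(B_1)$ we have $\nabla w=F(X)E(X)+O(\delta_j)$, and therefore
\[
A\nabla w=A_j\nabla p+(G(X)-G_j)E(X)+O(\delta_j).
\]
By the definition of $\{\cdot\}$,
\begin{equation}\label{flux}
\Big|\int_{U^\pm}(A\nabla w-A_j\nabla p)\cdot\nabla v\Big|\lesssim\delta_j\|\nabla v\|_{L^2(U^\pm)}\qquad\text{for all }v\in H^1(U^\pm).
\end{equation}
Let $\mathcal V=H_0^1(D_1)$ in cases (W) and (D). In case (N), let $\mathcal V$ consist of the restrictions to $D_1$ of the functions in $H_0^1(B_1)$. We have $\int_{D_1}A_j\nabla p\cdot\nabla v=0$ for $v\in\mathcal V$. By \eqref{flux} and the Lax--Milgram lemma, there is a unique $z\in\mathcal V$ such that $S_jp:=w+z$ is a solution, and $\|z\|_{H^1(D_1)}\lesssim\delta_j$. This gives the first bound in \eqref{S}. The bound for $\gamma_0$ follows from the trace theorem applied to $z$. The bound for $\gamma_1$ follows from \eqref{flux}, with $v$ an extension of $g$.
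\end{proof}

\subsection{Solutions of polynomial growth}
The next proof combines the compactness method of \cite{AL87} with an invariant cone argument.

\begin{proposition}\label{prop.A}
Let $L$ be large enough. Almost surely, $\dim\cA_l=\dim\cP_l(\hA)$ for $0\le l\le k$, and the following hold for large $j$.
\begin{itemize}
\item[(i)] There is an isomorphism $T_j:\cA_k\to\cP_k(A_j)$ that maps $\cA_l$ onto $\cP_l(A_j)$ for each $l\le k$. At unit scale, for $i=0,1$ and $g\in C_0^\infty(\Delta_{1/2})$,
\begin{equation}\label{T}
\|u-T_ju\|_1\lesssim\eta_j\|u\|_1,\qquad
|\langle\gamma_iu-\gamma_iT_ju,g\rangle|\lesssim\eta_j\|u\|_1\|g\|_{C^1}.
\end{equation}
\item[(ii)] Every solution $u$ in $D_{r_{j+1}}$ satisfies
\begin{equation}\label{exc}
\dist_{r_j}(u,\cA_k)\le L^{-k-3/4}\dist_{r_{j+1}}(u,\cA_k).
\end{equation}
\end{itemize}
\end{proposition}

\begin{proof}
Fix $l\le k$ and let $V_j=S_j\cP_l(A_j)$. For large $j$ this space has dimension $\dim\cP_l(\hA)$.

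\textbf{Step 1.} There is $C_0\ge1$, independent of $L$, such that for large $j$
\begin{align}
\|v\|_{r_{j+1}}&\le C_0L^l\|v\|_{r_j}&&\text{for }v\in V_{j+1},\label{a1}\\
\dist_{r_j}(v,V_j)&\lesssim(\delta_j+\delta_{j+1})\|v\|_{r_{j+1}}&&\text{for }v\in V_{j+1},\label{a2}\\
\dist_{r_j}(w,V_j)&\le C_0L^{-l-1}\|w\|_{r_{j+1}}&&\text{for solutions $w$ in }D_{r_{j+1}}.\label{a3}
\end{align}
Indeed, \eqref{a1} holds for polynomials of degree at most $l$, and hence for $V_{j+1}$ by \eqref{S}. For \eqref{a2}, let $v=S_{j+1}p$, and let $p'\in\cP_l(A_j)$ have the same Cauchy data as $p$. Since $|A_j-A_{j+1}|\lesssim\delta_j$, fact (A3) gives $\|p-p'\|_{r_j}\lesssim\delta_j\|p\|_{r_j}$. Now compare $v$ with $S_jp'$, using \eqref{S}.

Suppose that \eqref{a3} fails for infinitely many $j$. Rescale $r_{j+1}$ to $1$ and normalize $\|w\|_1=1$. By (A2), a subsequence converges in $L^2(D_{1/2})$ to a solution $w_0$ for $\hA$. By (A3), the Taylor polynomial $p\in\cP_l(\hA)$ of $w_0$ satisfies $\|w_0-p\|_{1/L}\le\frac12C_0L^{-l-1}$ for a suitable $C_0$. As $A_j\to\hA$ and $\delta_j\to0$, $p$ is a limit in $L^2(D_{1/L})$ of rescaled elements of $V_j$. This is a contradiction.

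We now fix $L$ with $L^{1/4}\ge2C_0$.

\textbf{Step 2.} For a nonzero solution $u$ in $D_{r_{j+1}}$, put $t_i=\dist_{r_i}(u,V_i)/\|u\|_{r_i}$ for $i=j,j+1$. Write $u=v+w$, where $v$ is the orthogonal projection of $u$ onto $V_{j+1}$ in $L^2(D_{r_{j+1}})$. Then $\|w\|_{r_j}\le L^{d/2}t_{j+1}\|u\|_{r_{j+1}}$. By \eqref{a1}, there is a deterministic $t_*>0$ such that $t_{j+1}\le t_*$ implies
\begin{equation}\label{growth}
\|u\|_{r_{j+1}}\le2C_0L^l\|u\|_{r_j}\le L^{l+1/4}\|u\|_{r_j}.
\end{equation}
In that case \eqref{a2} and \eqref{a3} give
\[
t_j\le2C_0^2L^{-1}t_{j+1}+C(\delta_j+\delta_{j+1})\le\tfrac12t_{j+1}+C(\delta_j+\delta_{j+1}).
\]
Choose $j_1$ so that Step 1 applies and the last term is at most $t_*/2$ for $j\ge j_1$. By downward induction, every $u\in V_J$ satisfies \eqref{growth} and
\begin{equation}\label{angle}
\dist_{r_j}(u,V_j)\lesssim\eta_j\|u\|_{r_j}
\end{equation}
for $j_1\le j<J$. In particular, $\|\cdot\|_{r_{j_1}}$ is a norm on $V_J$. Take an orthonormal basis of $V_J$ for this norm and let $J\to\infty$. By \eqref{growth} and Caccioppoli's inequality, a subsequence of these bases converges in each $L^2(D_r)$. The limits span a space $\cA'$ of solutions in $D$, of dimension $\dim\cP_l(\hA)$, on which \eqref{growth} and \eqref{angle} hold for all $j\ge j_1$. Thus $\cA'\subset\cA_l$.

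\textbf{Step 3.} The spaces $\cA'$ and $V_j$ have the same dimension. Hence \eqref{angle} implies $\dist_{r_j}(v,\cA')\le o(1)\|v\|_{r_j}$ for $v\in V_j$. Apply \eqref{a3} to $u-u'$ with $u'\in\cA'$. For large $j$ and every solution $u$ in $D_{r_{j+1}}$ we get
\[
\dist_{r_j}(u,\cA')\le2C_0L^{-l-1}\dist_{r_{j+1}}(u,\cA')\le L^{-l-3/4}\dist_{r_{j+1}}(u,\cA').
\]
If $u\in\cA_l$, iteration shows that $u$ agrees on each large $D_{r_j}$ with an element of $\cA'$. By \eqref{growth} this element does not depend on $j$. So $\cA_l=\cA'$, which proves the dimension formula and (ii).

For (i), take a basis of $\cA_k$ that is orthonormal for $\|\cdot\|_{r_j}$ and adapted to the flag $\cA_0\subset\dots\subset\cA_k$. For a basis element $u$, let $l$ be minimal with $u\in\cA_l$. By \eqref{angle} we can choose $T_ju\in\cP_l(A_j)$ with $\|u-S_jT_ju\|_{r_j}\lesssim\eta_j$. Extend $T_j$ linearly. Then \eqref{T} follows from \eqref{S} and Caccioppoli's inequality for the solution $u-S_jT_ju$. The first bound in \eqref{T} makes $T_j$ injective for large $j$, and the rest follows by counting dimensions.
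\end{proof}

\section{Large-scale harmonic measure and its higher-order analogues}\label{sec.M}

With $\cA_{-1}=\{0\}$, consider the following statement.

\medskip
\noindent$(\mathrm H_l)$\quad\emph{Almost surely, for every $u\in\cA_l$ there is $\pi_lu\in\cH_l$ such that $r^{-l}\|u-\pi_lu\|_r\to0$. The linear map $\pi_l:\cA_l\to\cH_l$ is onto, with kernel $\cA_{l-1}$.}
\medskip

By Proposition \ref{prop.A}, $\cA_0$ consists of the constants in cases (W) and (N), and is $\{0\}$ in case (D). So $(\mathrm H_0)$ holds. In this section we assume $(\mathrm H_l)$ for all $l<k$. Observe that $\pi_lu$ does not change when $A$ and $u$ are translated along $\Sigma$.

\subsection{Definitions}
Fix $\varphi\in C_0^\infty(\Delta_{1/8})$ with integral $1$ and vanishing moments of orders $1,\dots,k$. Put $\varphi_s=s^{1-d}\varphi(\cdot/s)$. We define linear maps $M_j(Q)$ and $N_j(Q)$ on $\cA_k$, smooth in $Q\in\Sigma$ where defined, which vanish on $\cA_{k-1}$ and satisfy
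\begin{equation}\label{div}
M_{j-1}-M_j=r_j\dv_QN_j .
\end{equation}
We also define a linear map $\cD$ on homogeneous polynomials of degree $k$.

\textbf{Case $k=1$.} Let $\mu_u=(\nabla'\gamma_0u,\gamma_1u)$ and $\psi(x')=\int_{1/L}^1x'\varphi_s(x')\,ds/s$. Then $\dv\psi=\varphi_{1/L}-\varphi$ and $\int\psi=0$. Put
\[
M_j(Q)u=(\varphi_{r_j}*\mu_u)(Q),\qquad N_j(Q)u=(\psi_{r_j}*\mu_u)(Q),
\]
and $\cD q=(\nabla'q,(\hA\nabla q)e_d)$.

\textbf{Case $k\ge2$.} Let $I=\{0,1\}$, $\{1\}$, $\{0\}$ in cases (W), (D), (N), respectively. The large-scale jet of $u$ at $Q$ is
\[
\cJ_j(Q)u=\big(\partial^\beta(\varphi_{r_j}*\gamma_iu)(Q)\big)_{i\in I,\ |\beta|+i\le k-1},
\]
where $\beta$ runs over tangential multi-indices. On the open set of $Q$ where $\cJ_j(Q)$ is bijective on $\cA_{k-1}$, let $\Pi_j(Q)u$ be the element of $\cA_{k-1}$ with the same jet as $u$. Put
\[
\Theta_j(Q)=\pi_{k-1}\Pi_j(Q),\qquad M_j=\nabla_Q\Theta_j,\qquad N_j=r_j^{-1}(\Theta_{j-1}-\Theta_j)\otimes\mathrm{Id}_{d-1},
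\]
and $\cD q=\nabla'q$. For $u\in\cA_{k-1}$ we have $\Theta_j(Q)u=\pi_{k-1}u$ for all $j$ and $Q$, so $M_ju$ and $N_ju$ vanish.

In both cases \eqref{div} holds by construction, and the definitions commute with translations along $\Sigma$. The values of $M_j$ and $N_j$ are unchanged on passing to unit scale. Moreover,
\begin{equation}\label{D}
|\cD q|\simeq|q|
\end{equation}
for $q$ homogeneous of degree $k$ in $\cP_k(\hA)$ or $\cP_k(A_j)$. Indeed, $\nabla'q$ controls all coefficients except that of $x_d^k$. By ellipticity, this last coefficient is controlled through $(\hA\nabla q)e_d$ if $k=1$, and through the equation if $k\ge2$.

\subsection{Increments}
For $u\in\cA_k$, let $q_j=q_j(u)$ be the homogeneous part of degree $k$ of $T_ju$.

\begin{lemma}\label{lem.inc}
There is a deterministic $C_1$ with the following property. For large $j$, the maps $M_j$, $M_{j-1}$ and $N_j$ are defined on $\overline{\Delta}_{r_j/4}$, and for all $u\in\cA_k$,
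\begin{gather}
|M_j(0)u-\cD q_j|\le o(1)|q_j|,\label{M1}\\
|M_j(0)u|\simeq|q_j|\simeq r_j^{-k}\dist_{r_j}(u,\cA_{k-1}),\label{M2}\\
\sup_{\overline\Delta_{r_j/4}}\Big(r_j|\nabla M_ju|+\sum_{n=0}^2r_j^n|\nabla^nN_ju|\Big)\le C_1\eta_j|M_j(0)u| .\label{M3}
\end{gather}
\end{lemma}

\begin{proof}
We work at unit scale. The map $T_j$ is nearly isometric and sends $\cA_{k-1}$ onto $\cP_{k-1}(A_j)$. This gives the second equivalence in \eqref{M2}. The first will follow from \eqref{M1} and \eqref{D}. No term in the lemma changes if an element of $\cA_{k-1}$ is added to $u$. We may therefore assume that $T_ju=q_j=:q$ and $|q|=1$, so that $\|u\|_1\simeq1$. It remains to prove \eqref{M1} and to bound the left side of \eqref{M3} by $C\eta_j$.

Let $k=1$. The data $\mu_q$, formed with $A_j$, are constant and equal $\cD q+o(1)$. By \eqref{T} and $\int\psi=0$, we have $M_ju=\mu_q+O(\eta_j)$ and $N_ju=O(\eta_j)$ in $C^2(\overline\Delta_{1/4})$. This proves the lemma for $k=1$.

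Let $k\ge2$, and let $\overline\cJ(Q)$ be the jet without mollification, acting on $\cP_k(A_j)$. Convolution with $\varphi_s$ reproduces polynomials of degree at most $k$. Hence \eqref{T} gives
\[
\cJ_n(\cdot)T_j^{-1}=\overline\cJ(\cdot)+O(\eta_j)\quad\text{in }C^2(\overline\Delta_{1/4}),\qquad n=j-1,\,j.
\]
By (A3), $\overline\cJ(Q)$ is bijective on $\cP_{k-1}(A_j)$, with uniformly bounded inverse. The element of $\cP_{k-1}(A_j)$ with the same jet as $q$ at $Q$ is $q-q(\cdot-Q)$. So for large $j$ the maps $\Pi_n$ are defined on $\overline\Delta_{1/4}$, and
\begin{equation}\label{Pi}
T_j\Pi_n(Q)u=q-q(\cdot-Q)+O(\eta_j)\quad\text{in }C^2(\overline\Delta_{1/4}),\qquad n=j-1,\,j.
\end{equation}

Next let $\overline\pi=\pi_{k-1}T_j^{-1}$ on $\cP_{k-1}(A_j)$. This map vanishes on $\cP_{k-2}(A_j)$. We claim that it is within $o(1)$, in operator norm, of the map that takes the homogeneous part of degree $k-1$. To see this, fix in the original variables a basis $(v_a)$ of $\cA_{k-1}$ adapted to the flag, with $v_a\in\cA_{l_a}\setminus\cA_{l_a-1}$. By the induction hypothesis, the functions $\tilde v_a=r_j^{-l_a}v_a(r_j\cdot)$ converge in $L^2(D_1)$ to the polynomials $\pi_{l_a}v_a$, which form a basis of $\cP_{k-1}(\hA)$. By \eqref{T}, the polynomials $T_j\tilde v_a$ converge to the same basis. Also, $\overline\pi T_j\tilde v_a$ equals $\pi_{k-1}v_a$ if $l_a=k-1$, and $0$ otherwise. The claim follows.

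Finally, $q-q(\cdot-Q)-Q\cdot\nabla'q$ belongs to $\cP_{k-2}(A_j)$. Applying $\overline\pi$ to \eqref{Pi}, we obtain
\[
\Theta_n(Q)u=\sum_{a=1}^{d-1}Q_a\,\overline\pi(\partial_aq)+O(\eta_j)\quad\text{in }C^2(\overline\Delta_{1/4}),\qquad n=j-1,\,j.
\]
The main term is linear in $Q$ and is the same for both values of $n$. Hence $\nabla M_ju$ and $\nabla^iN_ju$, $i\le2$, are $O(\eta_j)$. By the claim, $M_j(0)u=\nabla'q+o(1)$.
\end{proof}

\subsection{Convergence}

\begin{proposition}\label{prop.conv}
Almost surely, $M_j(0)u$ converges as $j\to\infty$ for every $u\in\cA_k$. The limit is nonzero if $u\notin\cA_{k-1}$.
\end{proposition}

\begin{proof}
Let $j_*$ be the least index such that the following hold for all $j\ge j_*$: the maps $M_j$, $M_{j-1}$, $N_j$ are defined on $\overline\Delta_{r_j/4}$; the kernel of $M_j(0)$ is $\cA_{k-1}$; \eqref{M3} holds; and $C_1\eta_j\le1$. By Lemma \ref{lem.inc}, $j_*<\infty$ almost surely. Write $j_*(Q)$ and $\eta_j(Q)$ for these variables evaluated at $A(\cdot+Q)$.

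The pairs $(A,u)$ with $u\in\cA_l$ form a Borel subset of a Polish space. The measurable selection theorem therefore gives universally measurable bases of the spaces $\cA_l$, and all the sets below are measurable.

Fix $\lambda\in(0,1/10)$ and integers $j_0<J$. Call $Q\in\Sigma$ \emph{stable} if $j_*(Q)\le j_0$ and
\begin{equation}\label{stable}
|M_j(Q)u-M_{j_0}(Q)u|\le5\lambda|M_{j_0}(Q)u|\qquad\text{for all }u\in\cA_k,\ j_0\le j\le J .
\end{equation}
By stationarity, the probability that $Q$ is stable does not depend on $Q$. We will show that
\begin{equation}\label{prob}
\bP(0\text{ is not stable})\lesssim\bP(j_*>j_0)+\lambda^{-2}\sum_{j>j_0}\E\,\eta_j^2=:b(j_0),
\end{equation}
with a constant independent of $J$.

\textbf{Step 1: good points.} Let $\Delta=\Delta_{r_J/4}$ and $\cG=\{Q:j_*(Q)\le j_0\}$. Let $\cG'$ be the set of $Q\in\cG\cap\Delta$ such that $|\cG\cap\Delta_r(Q)|\ge\frac12|\Delta_r|$ for all $r\le r_J$. The weak $(1,1)$ maximal inequality gives $|\Delta\setminus\cG'|\lesssim|\Delta_{2r_J}\setminus\cG|$. Thus
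\begin{equation}\label{good}
\E|\Delta\setminus\cG'|\lesssim b(j_0)|\Delta| .
\end{equation}
The event $\mathcal E=\{j_*\le j_0,\ C_1\eta_J\le\lambda\}$ satisfies $\bP(\mathcal E^c)\lesssim b(j_0)$. In the next step we fix a realization in $\mathcal E$. We give $\cA_k/\cA_{k-1}$ the Euclidean norm $u\mapsto|M_J(0)u|$ and write $\|\cdot\|$ for the corresponding operator norms. The dimension of this space is deterministic. By \eqref{M3},
\begin{equation}\label{top}
\|M_J(Q)-M_J(0)\|\le\lambda\qquad\text{for }Q\in\Delta .
\end{equation}

\textbf{Step 2: stopping time.} For $j_0\le j\le J$ let
\[
Z_j=\{Q\in\cG':\ \|M_i(Q)-M_J(Q)\|\le\lambda\text{ for }j\le i\le J\}.
\]
Then $Z_{j_0}\subset\dots\subset Z_J=\cG'$, and $\|M_j\|\le2$ on $Z_j$. For $j>j_0$ choose a smooth cutoff $\zeta_j$ that equals $1$ near $Z_j$, is supported within distance $r_j/10$ of $Z_j$, and satisfies $|\nabla^n\zeta_j|\lesssim r_j^{-n}$ for $n\le2$. Put $g_j=\zeta_jN_j$ and $f_j=r_j\dv g_j$.

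Let $P$ belong to the support of $\zeta_j$. Choose $Q\in Z_j$ with $|P-Q|\le r_j/8$, and let $Q'$ be any point of $\cG\cap\Delta_{r_j/8}(Q)$. We use \eqref{M3} with center $Q'$. Its first term gives $\|M_j(Q')\|\le2\|M_j(Q)\|\le4$. Since $|P-Q'|\le r_j/4$, the other terms then give
\[
\|g_j(P)\|+r_j^2\|\nabla^2g_j(P)\|\lesssim\eta_j(Q').
\]
Such points $Q'$ fill at least half of $\Delta_{r_j/8}(Q)$. So the square of the left side is at most $C\fint_{\Delta_{r_j}(P)}\eta_j^2$. Integration in $P$ yields
\[
\int_\Sigma\big(\|g_j\|^2+r_j^4\|\nabla^2g_j\|^2\big)\lesssim\int_{\Delta_{2r_J}}\eta_j^2 .
\]
By \eqref{div}, $f_i=M_{i-1}-M_i$ on $Z_i$. Hence, for $Q\in Z_j\setminus Z_{j-1}$,
\[
\Big\|\sum_{i=j}^Jf_i(Q)\Big\|=\|M_{j-1}(Q)-M_J(Q)\|>\lambda .
\]
We apply Lemma \ref{lem.max} to each matrix entry and obtain
\begin{equation}\label{stop}
|\cG'\setminus Z_{j_0}|\lesssim\lambda^{-2}\sum_{j>j_0}\int_{\Delta_{2r_J}}\eta_j^2 .
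\end{equation}

Every $Q\in Z_{j_0}$ is stable. Indeed, by \eqref{top}, all the maps $M_j(Q)$ with $j_0\le j\le J$ are within $2\lambda$ of the isometry $M_J(0)$, and $4\lambda\le5\lambda(1-2\lambda)$.

\textbf{Step 3: conclusion.} By stationarity and Fubini's theorem,
\[
\bP(0\text{ is not stable})\le\bP(\mathcal E^c)+|\Delta|^{-1}\,\E\big[\mathbf 1_{\mathcal E}\,|\Delta\setminus Z_{j_0}|\big].
\]
With \eqref{good} and \eqref{stop}, this proves \eqref{prob}.

The event that $0$ is not stable increases with $J$, so we may let $J\to\infty$ in \eqref{prob}. By Lemma \ref{lem.sq}, $b(j_0)\to0$ as $j_0\to\infty$. Hence, almost surely, for every rational $\lambda\in(0,1/10)$ there is $j_0\ge j_*$ such that \eqref{stable} holds at $Q=0$ for all $j\ge j_0$. One value of $\lambda$ shows that $M_j(0)u$ is bounded, and bounded away from zero if $u\notin\cA_{k-1}$. Letting $\lambda\to0$ then shows that it is a Cauchy sequence.
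\end{proof}

\section{Liouville theorems and large-scale regularity}\label{sec.proofs}

\begin{proposition}\label{prop.H}
The statement $(\mathrm H_k)$ holds for every $k\ge1$. Moreover, for large $j$,
\begin{equation}\label{equiv}
\dist_{r_j}(u,\cA_{k-1})\simeq r_j^k|\pi_ku|\qquad\text{for all }u\in\cA_k .
\end{equation}
\end{proposition}

\begin{proof}
We argue by induction, so the results of Section \ref{sec.M} are available. Let $u\in\cA_k$. By Proposition \ref{prop.conv} and \eqref{M2}, the sequence $q_j(u)$ is bounded. Each limit point $q$ lies in $\cH_k$, because $A_j\to\hA$. By \eqref{M1} it satisfies $\cD q=\lim M_j(0)u$. In view of \eqref{D}, $q_j(u)$ converges to some $q\in\cH_k$, and $q=0$ if and only if $u\in\cA_{k-1}$.

We next show that the lower-order terms disappear. Let $u_j=r_j^{-k}u(r_j\cdot)$. By \eqref{T}, there are polynomials $p_j$ of degree at most $k-1$ with
\[
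\|u_j-q-p_j\|_1\le o(1)(1+|p_j|).
\]
Since $u_j=L^ku_{j+1}(\cdot/L)$ and $q=L^kq(\cdot/L)$, it follows that
\[
|p_j-L^kp_{j+1}(\cdot/L)|\le o(1)(1+|p_j|+|p_{j+1}|).
\]
We have $|L^kp_{j+1}(\cdot/L)|\ge L|p_{j+1}|$ and $L\ge4$. Thus $|p_{j+1}|\le\frac12|p_j|+o(1)$ for large $j$, and $p_j\to0$. Consequently $r^{-k}\|u-q\|_r\to0$ along $r=r_j$, and hence along all $r\to\infty$.

So $\pi_ku=q$ exists, and the kernel of $\pi_k$ is $\cA_{k-1}$. The map is onto because $\dim\cA_k-\dim\cA_{k-1}=\dim\cH_k$. On the finite-dimensional space $\cA_k/\cA_{k-1}$, the linear maps $q_j$ converge to the injective map $\pi_k$. Hence $|q_j(u)-\pi_ku|\le o(1)|\pi_ku|$, and \eqref{equiv} follows from \eqref{M2}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm.reg}}]
Choose $j_2$ so that \eqref{exc} and \eqref{equiv} hold for $j\ge j_2$, and let $r_*=r_{j_2}$. It suffices to treat $r=r_j$ and $R=r_J$ with $j_2\le j\le J$. Normalize $\|u\|_{r_J}=r_J^k$. Let $v_j\in\cA_k$ be the best approximation of $u$ in $L^2(D_{r_j})$. By \eqref{exc},
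\[
r_j^{-k}\|u-v_j\|_{r_j}\le L^{-3(J-j)/4}.
\]
By \eqref{equiv}, $|\pi_kv_J|\lesssim1$ and
\[
|\pi_k(v_j-v_{j+1})|\lesssim r_j^{-k}\|v_j-v_{j+1}\|_{r_j}\lesssim L^{-3(J-j)/4}.
\]
Summation gives $|\pi_kv_j|\lesssim1$. Using \eqref{equiv} again,
\[
\dist_{r_j}(u,\cA_{k-1})\le\|u-v_j\|_{r_j}+\dist_{r_j}(v_j,\cA_{k-1})\lesssim r_j^k .\qedhere
\]
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm.Liou}}]
Part (i) and the bound $\|u\|_r=O(r^k)$ for $u\in\cA_k$ are contained in $(\mathrm H_k)$. The dimension is given by Proposition \ref{prop.A}. For (ii), apply \eqref{Ck1} with $k+1$ in place of $k$, and let $R\to\infty$ along a sequence on which $R^{-k-1}\|u\|_R\to0$. Then $u$ agrees on each large $D_r$ with an element of $\cA_k$. Since $\cA_k$ has finite dimension, this element does not depend on $r$ for large $r$. So $u\in\cA_k$, and $(\mathrm H_k)$ gives \eqref{asym}.
\end{proof}

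\section{$C^{1,\alpha}$ domains}\label{sec.dom}

Take $k=1$ in case (D) or (N), and put $e(u,r)=\inf_{v\in\cA_1}\|\nabla(u-v)\|_r$. We combine \eqref{exc} and \eqref{equiv} with the inequalities of Caccioppoli and Poincar\'e. This gives an almost surely finite $r_*$ such that, for $r_*\le s\le r$, every solution $w$ in $D_r$ and every $v\in\cA_1$,
\begin{equation}\label{flat}
e(w,s)\lesssim(s/r)^{3/4}e(w,r),\qquad\|\nabla v\|_r\simeq|\pi_1v| .
\end{equation}
The passage to curved boundaries is a perturbation argument of Campanato type. Constants may now depend on $\Omega$.

\begin{proof}[\textbf{Proof of Theorem \ref{thm.Lip}}]
Rotate so that the inner normal to $\Omega$ at $0$ is $e_d$. Put
\[
u=u_\e(\e\,\cdot),\qquad\Omega'=\e^{-1}\Omega,\qquad\Psi(r)=\Big(\fint_{\Omega'\cap B_r}|\nabla u|^2\Big)^{1/2}.
\]
Let $R=\rho/\e$, where $\rho$ is a small deterministic constant. We may assume $r_*\le R$, since otherwise \eqref{Lip} is trivial. It suffices to show that
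\[
\Psi^*:=\sup_{r_*\le r\le8R}\Psi(r)\lesssim\Psi(8R).
\]
In $B_{8R}$ the boundary of $\Omega'$ is a graph. Extend $u$ across it, by zero in the Dirichlet case and by vertical reflection in the Neumann case.

Let $r_*\le r\le R$. Then $\partial\Omega'\cap B_{2r}\subset\{|x_d|<tr\}$, where $t=C(\e r)^\alpha\le1/10$. Let $S=B_{2r}\cap\{|x_d|<2tr\}$. By (A4) and H\"older's inequality, there is $\sigma>0$ such that
\begin{equation}\label{strip}
r^{-d/2}\|\nabla u\|_{L^2(S)}\lesssim(\e r)^\sigma\Psi(8r)\le(\e r)^\sigma\Psi^* .
\end{equation}
We claim that there is a solution $w$ in $D_r$ with
\begin{equation}\label{comp}
\|\nabla(u-w)\|_r\lesssim(\e r)^\sigma\Psi^* .
\end{equation}
In the Dirichlet case, let $\zeta(x_d)$ vanish for $x_d<tr$, equal $1$ for $x_d>2tr$, and be linear in between. Put $\tilde u=\zeta u$. Poincar\'e's inequality on vertical segments gives $\|\nabla(u-\tilde u)\|_{L^2(D_r)}\lesssim\|\nabla u\|_{L^2(S)}$. It also gives $\|\nabla((1-\zeta)v)\|_{L^2(D_r)}\lesssim\|\nabla v\|_{L^2(D_r)}$ for $v\in H_0^1(D_r)$, and $\zeta v$ is a test function in $\Omega'$. In the Neumann case, put $\tilde u=u$, and use the even extension of a test function $v$ for $D_r$ as a test function in $\Omega'$. In both cases,
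\[
\Big|\int_{D_r}A\nabla\tilde u\cdot\nabla v\Big|\lesssim\|\nabla u\|_{L^2(S)}\|\nabla v\|_{L^2(D_r)}
\]
for all test functions $v$ for $D_r$. The Lax--Milgram lemma and \eqref{strip} give \eqref{comp}.

By \eqref{flat} and \eqref{comp}, there is a deterministic $\theta\in(0,1)$ such that
\[
e(u,\theta r)\le\tfrac12e(u,r)+C(\e r)^\sigma\Psi^*\qquad\text{for }r_*/\theta\le r\le R .
\]
We sum over the radii $r=\theta^iR\ge r_*$ and use $\|\nabla u\|_R\lesssim\Psi(8R)$. This yields
\[
\sum_ie(u,\theta^iR)\lesssim K:=\Psi(8R)+\rho^\sigma\Psi^* .
\]
Let $v_r\in\cA_1$ attain $e(u,r)$. By \eqref{flat}, $|\pi_1v_R|\lesssim\Psi(8R)$ and $|\pi_1(v_{\theta r}-v_r)|\lesssim e(u,r)$. Hence $|\pi_1v_r|\lesssim K$ and $\|\nabla u\|_r\lesssim K$ at all these radii. Since $\Omega'\cap B_r\subset D_r\cup S$, \eqref{strip} gives $\Psi(r)\lesssim K$ at these radii, and therefore for all $r\in[r_*,8R]$. Thus $\Psi^*\lesssim\Psi(8R)+\rho^\sigma\Psi^*$. The last term is absorbed if $\rho$ is small.
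\end{proof}

\appendix

\section{Basics in stochastic homogenization and elliptic systems}\label{app.A}

For (A1) and (A2) see \cite{JKO,GNO}. For the regularity statements in (A3) and (A4) see \cite{Gi}.

\medskip
\noindent\textbf{(A1) Correctors.} There is a stationary field $F(X)$ of linear maps of $\R^{m\times d}$, with $\E F=\mathrm{Id}$ and $\E|F|^2\le C(d,m,\Lambda)$, such that for each $E$ the rows of $FE$ are curl free and the rows of $GE$, where $G=AF$, are divergence free. The homogenized tensor is $\hA=\E\,G$. It satisfies \eqref{ell} with a constant depending only on $\Lambda$. Almost surely $\fint_{B_r}F\to\mathrm{Id}$ and $\fint_{B_r}G\to\hA$.

\medskip
\noindent\textbf{(A2) Qualitative homogenization.} Almost surely the following holds. Let $O$ be bounded and open, $s_n\to\infty$, $\nabla\cdot A(s_n\cdot)\nabla u_n=0$ in $O$, and $u_n\rightharpoonup u_0$ in $H^1(O)$. Then $A(s_n\cdot)\nabla u_n\rightharpoonup\hA\nabla u_0$ in $L^2(O)$.

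In particular, the boundary conditions (D) and (N) pass to the limit. By Caccioppoli's inequality, a sequence of solutions for $A(s_n\cdot)$ that is bounded in $L^2(D_1)$ has a subsequence converging in $L^2(D_{1/2})$ to a solution for $\hA$.

\medskip
\noindent\textbf{(A3) Constant coefficients.} Let $B$ be a constant elliptic tensor. Solutions for $B$ in $D_{1/2}$ are smooth in $\overline D_{1/4}$, with all derivatives controlled by the $L^2$ norm. By homogeneity, each homogeneous part of the Taylor series at $0$ is again a solution.

The block $B_{dd}$ is invertible. So $\gamma_0p$ and $\gamma_1p$ determine $\partial_dp$ on $\Sigma$, and the equation determines the higher normal derivatives recursively. It follows that, for $Q\in\Sigma$ and $I$ as in Section \ref{sec.M}, the map
\[
p\mapsto\big(\partial^\beta\gamma_ip(Q)\big)_{i\in I,\ |\beta|+i\le l}
\]
is a bijection from $\cP_l(B)$ onto the space of all such arrays. Its inverse depends smoothly on $B$ and $Q$. In particular, $\dim\cP_l(B)$ does not depend on $B$.

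\medskip
\noindent\textbf{(A4) Meyers' estimate.} Let $u$ be a weak solution in $\Omega'\cap B_{2r}$, where $\Omega'$ is a Lipschitz graph domain with $0\in\partial\Omega'$, and suppose that $u$ has zero Dirichlet or zero Neumann data on $\partial\Omega'\cap B_{2r}$. Then
\[
\Big(\fint_{\Omega'\cap B_r}|\nabla u|^p\Big)^{1/p}\le C\Big(\fint_{\Omega'\cap B_{2r}}|\nabla u|^2\Big)^{1/2},
\]
where $p>2$ and $C$ depend only on $d$, $m$, $\Lambda$ and the Lipschitz constant.

\section{A maximal inequality}\label{app.B}

The following is a standard Littlewood--Paley substitute for Doob's inequality.

\begin{lemma}\label{lem.max}
Let $g_j\in H^2(\R^n;\R^n)$ vanish for all but finitely many $j$, and let $f_j=r_j\dv g_j$. Then
\[
\Big\|\sup_j\Big|\sum_{i\ge j}f_i\Big|\Big\|_{L^2}^2\lesssim\sum_j\big(\|g_j\|_{L^2}^2+r_j^4\|\nabla^2g_j\|_{L^2}^2\big).
\]
\end{lemma}

\begin{proof}
Let $h_j=(1+r_j^2|\xi|^2)|\widehat g_j|$. The right side is comparable to $\sum\|h_j\|_{L^2}^2$, and
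\[
|\widehat f_j|\le\min\{r_j|\xi|,(r_j|\xi|)^{-1}\}\,h_j .
\]
By the Cauchy--Schwarz inequality, $f=\sum f_j$ satisfies $\|f\|_{L^2}^2\lesssim\sum\|h_j\|_{L^2}^2$. Let $K_j$ be the multiplier with symbol $e^{-r_j^2|\xi|^2}$. Then
\[
\sum_{i\ge j}f_i=K_jf+R_j,\qquad R_j=\sum_{i\ge j}(1-K_j)f_i-\sum_{i<j}K_jf_i .
\]
The function $\sup_j|K_jf|$ is bounded by a multiple of the Hardy--Littlewood maximal function of $f$. The bounds $1-e^{-t^2}\le t$ and $e^{-t^2}\le1/t$ give $|\widehat R_j|\le\sum_iL^{-|i-j|}h_i$. By Young's inequality, $\sum_j\|R_j\|_{L^2}^2\lesssim\sum_j\|h_j\|_{L^2}^2$. This controls $\sup_j|R_j|$ in $L^2$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AK} S. Armstrong and T. Kuusi, \emph{Elliptic homogenization from qualitative to quantitative}, arXiv:2210.06488.

\bibitem{AKM} S. Armstrong, T. Kuusi and J.-C. Mourrat, \emph{Quantitative Stochastic Homogenization and Large-Scale Regularity}, Springer, 2019.

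\bibitem{ASh} S. Armstrong and Z. Shen, \emph{Lipschitz estimates in almost-periodic homogenization}, Comm. Pure Appl. Math. 69 (2016).

\bibitem{ASm} S. Armstrong and C. Smart, \emph{Quantitative stochastic homogenization of convex integral functionals}, Ann. Sci. \'Ec. Norm. Sup\'er. 49 (2016).

\bibitem{AL87} M. Avellaneda and F.-H. Lin, \emph{Compactness methods in the theory of homogenization}, Comm. Pure Appl. Math. 40 (1987).

\bibitem{AL89} M. Avellaneda and F.-H. Lin, \emph{Un th\'eor\`eme de Liouville pour des \'equations elliptiques \`a coefficients p\'eriodiques}, C. R. Acad. Sci. Paris 309 (1989).

\bibitem{BFJR} P. Bella, J. Fischer, M. Josien and C. Raithel, \emph{Boundary layer estimates in stochastic homogenization}, preprint, 2024.

\bibitem{BDKY} I. Benjamini, H. Duminil-Copin, G. Kozma and A. Yadin, \emph{Disorder, entropy and harmonic functions}, Ann. Probab. 43 (2015).

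\bibitem{Ca} A. P. Calder\'on, \emph{Ergodic theory and translation-invariant operators}, Proc. Nat. Acad. Sci. U.S.A. 59 (1968).

\bibitem{DLM} G. David, L. Li and S. Mayboroda, \emph{Carleson measure estimates for the Green function}, Arch. Ration. Mech. Anal. 243 (2022).

\bibitem{Do} J. R. Dorronsoro, \emph{A characterization of potential spaces}, Proc. Amer. Math. Soc. 95 (1985).

\bibitem{FKP} R. Fefferman, C. Kenig and J. Pipher, \emph{The theory of weights and the Dirichlet problem for elliptic equations}, Ann. of Math. 134 (1991).

\bibitem{FO} J. Fischer and F. Otto, \emph{A higher-order large-scale regularity theory for random elliptic operators}, Comm. Partial Differential Equations 41 (2016).

\bibitem{FR} J. Fischer and C. Raithel, \emph{Liouville principles and a large-scale regularity theory for random elliptic operators on the half-space}, SIAM J. Math. Anal. 49 (2017).

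\bibitem{Gi} M. Giaquinta, \emph{Multiple Integrals in the Calculus of Variations and Nonlinear Elliptic Systems}, Princeton University Press, 1983.

\bibitem{GNO} A. Gloria, S. Neukamm and F. Otto, \emph{A regularity theory for random elliptic operators}, Milan J. Math. 88 (2020).

\bibitem{JKO} V. Jikov, S. Kozlov and O. Oleinik, \emph{Homogenization of Differential Operators and Integral Functionals}, Springer, 1994.

\bibitem{KLS} C. Kenig, F. Lin and Z. Shen, \emph{Homogenization of elliptic systems with Neumann boundary conditions}, J. Amer. Math. Soc. 26 (2013).

\bibitem{KS} C. Kenig and Z. Shen, \emph{Homogenization of elliptic boundary value problems in Lipschitz domains}, Math. Ann. 350 (2011).

\bibitem{Kr} U. Krengel, \emph{On the speed of convergence in the ergodic theorem}, Monatsh. Math. 86 (1978).

\bibitem{Ny} K. Nystr\"om, \emph{Uniform coarse ellipticity, $A_2$ weights, and boundary regularity}, arXiv:2610.31463.

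\bibitem{Ra} C. Raithel, \emph{A large-scale regularity theory for random elliptic operators on the half-space with homogeneous Neumann boundary data}, preprint, 2017.

\bibitem{SZ} Z. Shen and J. Zhuge, \emph{Large-scale harmonic measures and nontangential maximal functions in periodic homogenization}, arXiv:2603.21902.

\end{thebibliography}

\end{document}
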